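# Operator Scaling in Almost Matrix Multiplication Time

Claude

*Autonomous unpublished manuscript*

## Shifted Laplacians, Capacity, and Noncommutative Rank

**Abstract.** We show that a completely positive map on $n\times n$ matrices with $k$ Kraus operators can be scaled to within $\epsilon$ of doubly stochastic in
$$kn^{\omega}\cdot\log\kappa\cdot(n\log\kappa/\epsilon)^{o(1)}$$
arithmetic operations, where $\kappa$ bounds the condition number of a scaling. For polynomially bounded $\kappa$ and $1/\epsilon$, this is within a factor $n^{o(1)}$ of the cost of evaluating the map once. Earlier general algorithms either took $\mathrm{poly}(1/\epsilon)$ iterations or optimized dense quadratic forms in $\Theta(n^2)$ variables. A second bound, independent of $\kappa$, computes noncommutative rank in $kn^{\omega+1+o(1)}$ real arithmetic operations for polynomially bounded entries. This saves a factor of almost $n$ over alternating minimization.

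We build on the decreasing-shift method of Ahmadinejad, Jambulapati, Saberi and Sidford for M-matrices. The shifted Hessians of operator scaling have completely positive inverses. We prove that each inverse can be learned from $n^{o(1)}$ evaluations as a sum of $n^{o(1)}$ Kronecker products. We also prove that the same inverses approximately solve the norm-constrained Newton step.

## 1 Introduction

Sinkhorn's theorem says that the rows and columns of a positive matrix can be rescaled to make it doubly stochastic. Gurvits [Gur04] extended this theory to *completely positive* (CP) maps
$$T(X)=\sum_{i=1}^kA_iXA_i^\top,\qquad T^*(X)=\sum_{i=1}^kA_i^\top XA_i,\qquad A_i\in\mathbb R^{n\times n}.$$
The resulting problem, *operator scaling*, has become a basic tool in noncommutative identity testing, invariant theory, the study of Brascamp–Lieb inequalities, and covariance estimation [GGOW20, BFG+19].

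For invertible $L,R$, let $T_{L,R}$ be the CP map whose Kraus operators are $LA_iR^\top$ in place of $A_i$. The pair $(L,R)$ is an *$\epsilon$-scaling* if
$$\|T_{L,R}(I)-I\|_1+\|T_{L,R}^*(I)-I\|_1\le\epsilon .$$
Here $\|\cdot\|_1$ is the trace norm, which dominates the customary Frobenius error. We normalize $\operatorname{tr}T(I)=n$. We write $t_T$ for the time to evaluate $T$ or $T^*$, so $t_T=O(kn^\omega)$, where $\omega$ is an admissible matrix multiplication exponent.

A matrix with $m$ nonzero entries can be scaled to high accuracy in $\tilde O(m\log\kappa)$ time [CMTV17, ALOW17]. To our knowledge, no comparable bound was known for operators. We prove one.

**Theorem 1 (Operator Scaling in Almost Matrix Multiplication Time).** Let $\epsilon\in(0,1)$ and $\kappa\ge2$ be given. Suppose $T$ has a $0$-scaling by matrices of condition number at most $\kappa$. Then with high probability an $\epsilon$-scaling can be computed in time
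$$(t_T+n^\omega)\cdot\log\kappa\cdot(n\log\kappa/\epsilon)^{o(1)}.$$

Exact scalings may be badly conditioned, or may not exist. Our second bound depends only on the *capacity* $\operatorname{cap}(T)=\inf_{X\succ0}\det T(X)/\det X$.

**Theorem 2 (Scaling Without a Condition Number).** Given $\epsilon\in(0,1)$ and $F\ge1$ with $\operatorname{cap}(T)\ge e^{-F}$, with high probability an $\epsilon$-scaling can be computed in time
$$(t_T+n^\omega)\cdot(F/\epsilon)\cdot(nF/\epsilon)^{o(1)}.$$

Time means operations in exact real arithmetic; we do not analyze bit complexity. A factor $x^{o(1)}$ means that for every fixed $\nu>0$ there is an algorithm with factor $O(x^\nu)$. The dependence on $1/\epsilon$ in Theorem 1 is thus subpolynomial, but not polylogarithmic. For exponentially small $\epsilon$, the second-order methods of Section 1.2 remain faster.

### 1.1 Scalings, Laplacians, and Positive Inverses

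For positive definite $S=S_1\oplus S_2$, define
$$f(S)=\langle S_1,T(S_2)\rangle-\ln\det S. \tag{1}$$
Minimizing over $S_1$ gives $\inf f=n+\ln\operatorname{cap}(T)$. Exact scalings correspond to critical points $S=L^\top L\oplus R^\top R$. Up to a change of signs, the Hessian of $f$ along geodesics has the following form.

**Definition 1 (Laplacian).** A *Laplacian* is a map $\mathcal L(X)=\frac12(NX+XN)-\Phi(X)$, where $\Phi=\Phi^*$ is CP and $N\succeq\Phi(I)$. For $\alpha>0$ put
$$\mathcal M_\alpha=\mathcal L+\alpha\mathcal I,\qquad \Psi_\alpha=\alpha\mathcal M_\alpha^{-1}.$$

The map $\mathcal M_\alpha$ is a noncommutative M-matrix. The inverse of an M-matrix is entrywise nonnegative, and the inverse of $\mathcal M_\alpha$ is CP.

Two obstacles separate this observation from a fast algorithm. First, $\mathcal L$ acts on $\Theta(n^2)$ variables and has no underlying graph to sparsify. Second, the quadratic model of $f$ is accurate only for steps of bounded spectral norm, so a Newton step is a semidefinite program.

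### 1.2 Previous Work

**First-order methods.** Alternating minimization [Gur04, GGOW20] costs $O(t_T+n^\omega)$ per iteration. Its standard analysis gives $O(F/\epsilon^2)$ iterations for Frobenius error $\epsilon$, and $O(nF/\epsilon^2)$ for our error measure. Linear convergence is known under a spectral gap assumption [KLR19]. We assume no gap.

**Second-order methods.** Allen-Zhu, Garg, Li, Oliveira and Wigderson [AGL+18] obtained polylogarithmic dependence on $1/\epsilon$ by a geodesic box-constrained Newton method; see also [BFG+19, HNW23]. Their work is the closest to ours, and our outer iteration and regularizer follow [AGL+18, BFG+19]. These methods use a Hessian with $\Theta(n^4)$ entries, which takes $O(n^{2\omega})$ time to factor. For $k=n^{o(1)}$, $\kappa=\mathrm{poly}(n)$ and, say, $\epsilon=n^{-10}$, every previous general bound we know is at least $n^4$. Theorem 1 gives $n^{\omega+o(1)}$.

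**Commutative cases.** The matrix scaling algorithms of [CMTV17, ALOW17] implement the Newton step with graph algorithms. Jambulapati, Li and Tian [JLT25] treat frame scaling by sparsifying an implicitly given graph Laplacian. They build on [JLM+23], which recovers preconditioners from matrix–vector products along a sequence of shifts. In these problems the Hessian is an ordinary graph Laplacian.

**Kronecker approximation.** Approximating an operator or its inverse by a short sum of Kronecker products is studied in [DUC22, Voe23]. Channels with few Kraus operators are used as approximations in [LW17], and query bounds for structured matrix families appear in [AAC+25]. We need a spectral-norm guarantee together with a subpolynomial number of queries.

**Noncommutative rank.** The scaling test of [GGOW20] takes $\tilde O(n^2)$ iterations for small integer entries, hence $\tilde O(kn^{\omega+2})$ operations. Random substitution with the degree bound of [DM17] requires the rank of a matrix of order about $n^2$. Further polynomial-time algorithms appear in [IQS18, FSG23]. Several of these algorithms are deterministic and have bit complexity bounds, which ours does not.

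### 1.3 Overview of Approach

Ahmadinejad, Jambulapati, Saberi and Sidford [AJSS18] solve an M-matrix $M$ by lowering the shift in $M+\alpha I$. A solver at one shift preconditions the next. The resulting slower solver is called a few times to extract a short description, namely two diagonal scalings, whose existence follows from positivity of the inverse. That description gives a fast solver again, so the costs do not compound.

We use this scheme with a different description, an approximation of $\Psi_\alpha$ by a short sum of Kronecker products. Complete positivity allows us to learn it from the slow solver. Its error is only additive, but a resolvent identity turns it into a preconditioner.

The shifted inverses also remove the second obstacle, because they do not increase the spectral norm. We apply $\Psi_\alpha$ to the gradient, truncate the eigenvalues, and apply $\Psi_\alpha$ again. For one of logarithmically many shifts, this gives a good constrained Newton step.

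### 1.4 Overview of Results

Call a CP map $\Psi$ *doubly substochastic* if $\Psi(I)\preceq I$ and $\Psi^*(I)\preceq I$. Our main technical result is the following.

**Theorem 3 (Compression).** For every $\nu>0$ there is a constant $c_\nu$ with the following property. Let $\Psi$ be doubly substochastic, $\epsilon\in(0,1)$, and $r=n^\nu(2\log_2 n/\epsilon)^{c_\nu}$. Using $O(r)$ evaluations of $\Psi,\Psi^*$ and $O(rn^\omega)$ further time, one can with high probability find a map $\mathcal H(X)=\sum_jB_jXC_j^\top$ with $O(r)$ terms such that
$$\|\Psi(X)-\mathcal H(X)\|_F\le\epsilon\|X\|_F\quad\text{for all }X.$$

Theorems 1 and 2 have the following applications.

- **Noncommutative rank** can be computed in $kn^\omega(n\log(knM))^{1+o(1)}$ operations when the entries are integers of magnitude at most $M$.
- **Capacity and Kronecker covariance estimation** can be solved to accuracy $\epsilon$ in the time of Theorem 1.

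### 1.5 Paper Organization

Section 2 fixes notation and tools. Section 3 proves two short lemmas that contain the core of the method. Section 4 proves Theorem 3, and Section 5 uses it to invert shifted Laplacians. Section 6 proves Theorems 1 and 2, and Section 7 gives the applications. Two proofs are deferred to the appendices.

## 2 Preliminaries

### 2.1 Notation

**Matrices.** We assume $n\ge2$. We write $\|X\|$, $\|X\|_F$ and $\|X\|_1$ for the spectral, Frobenius and trace norms, and $\langle X,Y\rangle=\operatorname{tr}X^\top Y$. All projections are orthogonal. The *corank* of a projection $Q$ is $\operatorname{rank}(I-Q)$.

**Maps.** A linear map $\mathcal E$ on $\mathbb R^{n\times n}$ is viewed as an $n^2\times n^2$ matrix, with spectral norm $\|\mathcal E\|$ and Schatten norm $\|\mathcal E\|_p$. We fix $q=\lceil\log_2n\rceil$ and $p=4q+2$. Then $(n^2)^{2/p}\le2$, so
$$\|\mathcal E\|^2\le\|\mathcal E\|_p^2\le2\|\mathcal E\|^2 .$$

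**Kronecker sums.** The map $X\mapsto BXC^\top$ is written $B\otimes C$. It is an *atom* if $\|B\|,\|C\|\le1$. A *Kronecker sum* is a nonnegative combination of atoms. Its *length* is the number of terms, and its *weight* is the sum of the coefficients. For a projection $Q$ we put $\mathcal E_Q=(Q\otimes Q)\mathcal E(Q\otimes Q)$.

### 2.2 Completely Positive Maps

The following facts are proved in Appendix A.

**Lemma 1.**

(a) A doubly substochastic $\Psi$ satisfies $\|\Psi\|\le1$, and $\|\Psi(X)\|\le\|X\|$ for symmetric $X$.

(b) A Laplacian satisfies $0\le\langle X,\mathcal LX\rangle\le\langle X,NX+XN\rangle$. Each $\Psi_\alpha$ is doubly substochastic.

(c) Suppose a linear map $\hat\Psi$ is within a known distance $\tau$ of a doubly substochastic $\Psi$. Then there is a doubly substochastic map within $4n^2\tau$ of $\Psi$ that can be evaluated with two calls to $\hat\Psi$. Its adjoint can be evaluated with two calls to $\hat\Psi^*$.

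### 2.3 Computation and Sampling

We use exact real arithmetic with comparisons, square roots and Gaussian samples. A *unit* of cost is one evaluation of the input map or its adjoint, or $O(n^\omega)$ other operations.

**Diagonalization.** For symmetric $S$, an orthogonal $U$ and a diagonal $E$ with $\|S-UEU^\top\|\le\tau\|S\|$ can be computed in $\mathrm{polylog}(n/\tau)$ units [Sob24]. (A Cholesky QR step makes the nearly orthogonal output of that algorithm exactly orthogonal.) Applied to the symmetric dilation of any matrix $Z$, this gives $C$ with $\|C\|\le1$ and $\langle C,Z\rangle\ge\frac12\|Z\|_1$.

**Failure probability.** Let $\ell$ be a large constant times the logarithm of the product of the problem parameters. These are $n$, $1/\epsilon$ and, where present, $K$, $F$ and $\log\kappa$. Each sampling step below fails with probability at most $e^{-\ell}$, and there are polynomially many such steps. We argue on the event that none fails.

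**Concentration.** We use two bounds from [Tro15, Theorem 4.1.1 and Corollary 6.2.1], for $n_1\times n_2$ matrices.

- If $X$ is centered Gaussian with *variance* $\max(\|\mathbb EXX^\top\|,\|\mathbb EX^\top X\|)\le v$, then $\Pr[\|X\|^2\ge tv]\le(n_1+n_2)e^{-t/2}$.
- For $\xi\le1$, the mean of $r$ independent copies of a random matrix of norm at most $b$ is within $\xi b$ of its expectation, except with probability $(n_1+n_2)e^{-r\xi^2/4}$.

Truncating at $b=O(\ell+\log(1/\xi))v$ combines them into the following statement.

**Fact 2.** Let $X,Y$ be centered Gaussian matrices of variance at most $v$. Let $Z$ be a matrix-valued function of them with $\|Z\|=O(\|X\|^2+\|Y\|^2)$. If all dimensions are $\mathrm{poly}(n)$, then the mean of $\mathrm{poly}(\ell/\xi)$ samples of $Z$ is within $\xi v$ of $\mathbb EZ$ in spectral norm.

Viewing $X,Y$ as vectors, we may also apply this with $\|X\|_F,\|Y\|_F$ and $v=\max(\mathbb E\|X\|_F^2,\mathbb E\|Y\|_F^2)$.

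## 3 A Technical Overview of Approach

This section isolates our two uses of the shifted inverses. Lemma 3 is stated for exact inverses; Section 6 accounts for the errors.

### 3.1 From Constrained Newton Steps to Shifted Systems

For symmetric $X$, let $\operatorname{clip}(X)$ be obtained by truncating its eigenvalues to $[-1,1]$. This is the Frobenius projection onto the unit ball of the spectral norm. The next proof is a Littlewood–Paley decomposition built from resolvents.

**Lemma 3.** Let $\mathcal L\succeq\mu\mathcal I$ be a Laplacian, with $\mu>0$. Put $\alpha_j=2^j\mu$ and $\Psi_j=\Psi_{\alpha_j}$, and choose $m\ge0$ with $\alpha_m\ge2\|N\|$. For symmetric $g$, define
$$\operatorname{val}(X)=\langle g,X\rangle-\langle X,\mathcal LX\rangle,\qquad X_j=\Psi_j\operatorname{clip}\!\big(\Psi_jg/(2\alpha_j)\big).$$
Then $\|X_j\|\le1$, and every symmetric $X$ with $\|X\|\le1$ satisfies
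$$\max_{0\le j\le m}\operatorname{val}(X_j)\ge\operatorname{val}(X)/(m+2)^2 .$$

*Proof.* Let $v_j(W)=\langle\Psi_jg,W\rangle-\alpha_j\|W\|_F^2$. Its maximizer over $\|W\|\le1$ is $\operatorname{clip}(\Psi_jg/(2\alpha_j))$. Since $\Psi_j\mathcal L\Psi_j\preceq\alpha_j\mathcal I$, we have $\operatorname{val}(\Psi_jW)\ge v_j(W)$. Hence $\operatorname{val}(X_j)\ge\max_{\|W\|\le1}v_j(W)$. Lemma 1 gives $\|X_j\|\le1$.

The identities $\Psi_{j+1}-\Psi_j=\Psi_j(\mathcal I-\Psi_{j+1})$ and $\mathcal I-\Psi_m=\Psi_m\mathcal L/\alpha_m$ give
$$X=\Psi_0X+\sum_{j<m}\Psi_j(X-\Psi_{j+1}X)+\Psi_m(\mathcal LX/\alpha_m).$$
Each of the $m+2$ terms has the form $\Psi_jW$, where
$$\|W\|\le2\quad\text{and}\quad\alpha_j\|W\|_F^2\le\langle X,\mathcal LX\rangle .$$
The first bound follows from Lemma 1 and $\|\mathcal LX\|\le2\|N\|$. The second holds because each eigenvalue $x\in[\alpha_0,\alpha_m]$ of $\mathcal L$ is at least each of $\alpha_0$, $\alpha_jx^2/(2\alpha_j+x)^2$ and $x^2/\alpha_m$.

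Some term has $\langle\Psi_jg,W\rangle\ge\langle g,X\rangle/(m+2)$. For that term, $W/(m+2)$ has norm at most one and $v_j(W/(m+2))\ge\operatorname{val}(X)/(m+2)^2$. ∎

### 3.2 Lowering the Shift

Call a linear map $\mathcal Z$ a *$\tau$-solver* for $\mathcal M$ if $\|\mathcal I-\mathcal Z\mathcal M\|\le\tau$. Richardson iteration turns it into the $\tau^t$-solver $\sum_{i<t}(\mathcal I-\mathcal Z\mathcal M)^i\mathcal Z$. Part (a) below is the preconditioning bound of [AJSS18] in our setting.

**Lemma 4.** Let $b=\sigma a$ with $0<\sigma<1$, and let $\mathcal Z$ be a $(\sigma/8)$-solver for $\mathcal M_a$.

(a) $\mathcal Z$ is a $(1-\sigma/2)$-solver for $\mathcal M_b$.

(b) If $\|\mathcal H-\Psi_b\|\le\sigma/4$, then $(\mathcal I+(\sigma^{-1}-1)\mathcal H)\mathcal Z$ is a $\frac12$-solver for $\mathcal M_b$.

*Proof.* Let $\mathcal G=\mathcal M_b^{-1}\mathcal M_a=\mathcal I+(\sigma^{-1}-1)\Psi_b$. Then $\sigma\mathcal I\preceq\mathcal G^{-1}\preceq\mathcal I$. For any map $\tilde{\mathcal G}$,
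$$\mathcal I-\tilde{\mathcal G}\mathcal Z\mathcal M_b=(\mathcal G-\tilde{\mathcal G})\mathcal G^{-1}+\tilde{\mathcal G}(\mathcal I-\mathcal Z\mathcal M_a)\mathcal G^{-1}.$$
For $\tilde{\mathcal G}=\mathcal I$, the right side has norm at most $1-\sigma+\sigma/8$. For $\tilde{\mathcal G}=\mathcal I+(\sigma^{-1}-1)\mathcal H$, we have $\|\mathcal G-\tilde{\mathcal G}\|\le\frac14$ and $\|\tilde{\mathcal G}\|\le2/\sigma$, so the norm is at most $\frac12$. ∎

Part (a) alone would multiply the cost by about $1/\sigma$ at every shift. We use it only to learn $\mathcal H$. The solver in part (b) calls $\mathcal Z$ just once.

## 4 Compressing Completely Positive Maps

Throughout this section $\Psi=\sum_iA_i\otimes A_i$ is doubly substochastic. Its Kraus operators are used only in the analysis.

We build $\mathcal H$ greedily, adding atoms that correlate with the current error. The difficulty is that the error may be concentrated on matrices of very unequal height and width, such as $xe_1^\top$. A query of that shape reveals little about $\Psi$. We therefore learn $\Psi$ outside an exceptional subspace, and shrink this subspace in stages.

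**Definition 2 (Sketch).** A *$(D,\epsilon)$-sketch* of $\Psi$ is a projection $Q$ of corank at most $D$ and a Kronecker sum $\mathcal H$ such that $\|(\Psi-\mathcal H)_Q\|\le\epsilon$.

**Definition 3 (Test).** A *test* is a centered, jointly Gaussian pair of $n\times n$ matrices $(X,Y)$ with $\mathbb E\|X\|_F^2\le1$ and $\mathbb E\|Y\|_F^2\le1$. We identify it with the functional
$$\Gamma(\mathcal F)=\mathbb E\langle Y,\mathcal FX\rangle,$$
which satisfies $|\Gamma(\mathcal F)|\le\|\mathcal F\|$. The test is *$d$-flat* if $\mathbb E[XX^\top+X^\top X+YY^\top+Y^\top Y]\preceq I/d$. Its *restriction* to $Q$ is the test $(QXQ,QYQ)$, with functional $\mathcal F\mapsto\Gamma(\mathcal F_Q)$. It is *supported on $Q$* if it equals this restriction.

The parameters $D$ and $d$ are positive reals and may be less than one.

### 4.1 Probing the Error

As in greedy approximation in smooth Banach spaces [DDGS97], we measure progress with a smooth norm. The next lemma samples the gradient of that norm. It is proved in Appendix B.

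**Lemma 5 (Probe).** There is an absolute constant $c_0\in(0,1)$ such that the following holds. Let $\epsilon\in(0,1)$, $0<d\le n$ and $\Delta=c_0\epsilon^{12}/p$. Let $\mathcal E=\mathcal E_Q$ satisfy $\|\mathcal E\|_p^2\le2$. Using $\mathrm{poly}(\ell)$ units and calls to $\mathcal E,\mathcal E^*$, we can either certify that $\|\mathcal E\|\le\epsilon$, or find

- a test $\Gamma$ supported on $Q$, which can be sampled with $O(p)$ calls, and
- a projection $Q'\preceq Q$ with $\operatorname{rank}(Q-Q')\le44d$, such that the restriction $\Gamma'$ of $\Gamma$ to $Q'$ is $d$-flat.

These satisfy:

(i) $\Gamma(\mathcal E)\ge\epsilon/12$.

(ii) If $\|\mathcal F\|\le3$, $\Gamma(\mathcal F)\ge\gamma>0$ and $s=\epsilon\gamma/(36p)$, then $\|\mathcal E-s\mathcal F\|_p^2\le\|\mathcal E\|_p^2-s\epsilon\gamma/2$.

(iii) If $\Gamma(\mathcal F)-\Gamma'(\mathcal F)\ge\epsilon/50$ for some $\mathcal F$ with $\|\mathcal F\|\le1$, then $\|\mathcal E_{Q'}\|_p^2\le\|\mathcal E\|_p^2-\Delta$.

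A first consequence is a crude but fast substitute for noncommutative Grothendieck rounding [NRV14].

**Lemma 6.** Let $\|\mathcal B\|\le1$, $\epsilon\in(0,1)$ and $0<D'\le n$. Using $\mathrm{poly}(\ell/\epsilon)$ units and calls to $\mathcal B,\mathcal B^*$, we can find one of the following:

(a) matrices $B,C$ of norm at most one with $\langle C,\mathcal BB\rangle\ge D'(\epsilon/\ell)^{O(1)}$;

(b) a projection $Q$ of corank at most $D'$ with $\|\mathcal B_Q\|\le\epsilon$.

*Proof.* Set $d=D'\Delta/88$ and $Q=I$, and repeatedly probe $\mathcal E=\mathcal B_Q$. If the probe certifies $\|\mathcal E\|\le\epsilon$, return $Q$. Otherwise estimate $\Gamma'(\mathcal B)$ to within $\epsilon/1000$ by a sample mean.

If this mean is at least $\epsilon/20$, some sample has $\langle Y,\mathcal BX\rangle\ge\epsilon/20$. By flatness and the Gaussian tail bound, all samples have $\|X\|^2,\|Y\|^2\le4\ell/d$. Rescaling gives (a), with value at least $\epsilon d/(80\ell)$.

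If the mean is smaller, (i) gives $\Gamma(\mathcal B)-\Gamma'(\mathcal B)\ge\epsilon/50$, and we replace $Q$ by $Q'$. By (iii) this happens at most $2/\Delta$ times. So the corank never exceeds $88d/\Delta=D'$. ∎

### 4.2 Finding a Correlated Atom

To a test we associate the map $\Lambda(B)=\mathbb E[Y^\top BX]$, so that
$$\Gamma(B\otimes C)=\langle C,\Lambda B\rangle .$$
The next lemma handles tests of unequal shape. If the columns of a test avoid the exceptional subspace, then a useful left factor already occurs in the sketch. The normalization in the proof is that of the Petz recovery map, as used in [BK02].

**Lemma 7.** Let $(Q,\mathcal H)$ be a sketch with error at most $\beta^2/2$ and weight at most $W$. Let a test satisfy $X=QX$, $Y=QY$ and $\Gamma(\Psi)\ge\beta>0$. Then some atom $B\otimes C$ of $\mathcal H$ has $\|\Lambda B\|_1\ge\beta^2/(2W)$.

*Proof.* Let $U=\mathbb EX^\top X$ and $V=\mathbb EY^\top Y$. Both have trace at most one. Negative powers below are taken on their ranges, which contain the rows of $X$ and $Y$ almost surely. With an independent copy $(X_2,Y_2)$, define
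$$X^\circ=XU^{-1/2}X_2^\top,\qquad Y^\circ=YV^{-1/2}Y_2^\top,\qquad\Gamma^\circ(\mathcal F)=\mathbb E\langle Y^\circ,\mathcal FX^\circ\rangle .$$
Then $X^\circ=QX^\circ Q$ and $\mathbb E\|X^\circ\|_F^2=\operatorname{tr}U\le1$, and likewise for $Y^\circ$. Hence $|\Gamma^\circ(\Psi-\mathcal H)|\le\beta^2/2$. By independence,
$$\Gamma^\circ(B\otimes C)=\big\langle V^{-1/2}(\Lambda C)U^{-1/2},\,\Lambda B\big\rangle. \tag{2}$$
In particular $\Gamma^\circ(\Psi)=\sum_i\|V^{-1/4}(\Lambda A_i)U^{-1/4}\|_F^2$. Cauchy–Schwarz and $\|\Psi\|\le1$ give
$$\beta\le\sum_i\big\langle V^{1/4}A_iU^{1/4},\,V^{-1/4}(\Lambda A_i)U^{-1/4}\big\rangle\le\big\langle V^{1/2},\Psi(U^{1/2})\big\rangle^{1/2}\,\Gamma^\circ(\Psi)^{1/2}\le\Gamma^\circ(\Psi)^{1/2}.$$
So $\Gamma^\circ(\mathcal H)\ge\beta^2/2$, and some atom of $\mathcal H$ has $\Gamma^\circ(B\otimes C)\ge\beta^2/(2W)$.

For unit vectors $x,y$ we have $\mathbb E\langle YV^{-1/2}y,\,CXU^{-1/2}x\rangle\le1$, again by Cauchy–Schwarz. Thus $\|V^{-1/2}(\Lambda C)U^{-1/2}\|\le1$, and (2) is at most $\|\Lambda B\|_1$. ∎

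**Lemma 8.** Let $\Gamma$ be a $d$-flat test with $\Gamma(\Psi)\ge\eta>0$. Let $(Q_0,\mathcal H_0)$ be a $(D,\eta^2/128)$-sketch of length at most $r$ and weight at most $W$, where $r,W\ge1$ and $d\le D\le n$. Put $\chi=D/d$. With $\mathrm{poly}(rW\chi\ell/\eta)$ samples and units, we can find an atom $\mathcal A$ with $\Gamma(\mathcal A)\ge\gamma$, where
$$1/\gamma=O(W/\eta^2)+(\chi\ell/\eta)^{O(1)}. \tag{3}$$

*Proof.* We may replace each factor $B$ of $\mathcal H_0$ by $Q_0BQ_0$. Let $P=I-Q_0$ and
$$\pi(Z)=Z-Q_0ZQ_0=PZ+Q_0ZP .$$
The map $\pi$ is an orthogonal projection, and
$$\|\pi Z\|\le2\|Z\|,\qquad\|\pi Z\|_1\le2D\|Z\|,\qquad\|\pi Z\|_F^2\le2D\|Z\|^2. \tag{4}$$
Write $A_i=A_i'+A_i''$ with $A_i''=\pi A_i$. This splits $\Gamma(\Psi)$ into four sums, one of which is at least $\eta/4$. We generate candidate atoms for all four cases. We then estimate their values with fresh samples and return the best, losing at most a factor of two.

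*Case 1: $\sum_i\Gamma(A_i'\otimes A_i')\ge\eta/4$.* The sum equals $\Gamma(\Psi_{Q_0})$, so $\Gamma(\mathcal H_0)\ge\eta/8$. Some atom of $\mathcal H_0$ has value at least $\eta/(8W)$.

*Case 2: $\sum_i\Gamma(A_i'\otimes A_i'')\ge\eta/4$.* For $(P_1,P_2)$ equal to $(P,I)$ or $(Q_0,P)$, we have
$$\sum_i\langle A_i,P_1(\Lambda A_i')P_2\rangle\ge\eta/8 .$$
The left side is the value on $\Psi$ of the test $(Q_0XP_2,\,Q_0YP_1)$. Lemma 7 with $\beta=\eta/8$ gives a left factor $B$ of $\mathcal H_0$ with
$$\|\pi\Lambda B\|_1\ge\|P_1(\Lambda B)P_2\|_1\ge\eta^2/(128W).$$
For every left factor $B$ of $\mathcal H_0$, use Fact 2 to estimate $\Lambda B$ to spectral error $\xi/d$, where $\xi=\eta^2/(2000W\chi)$. By (4), this gives a matrix $Z$ with $\|Z-\pi\Lambda B\|_1\le\eta^2/(1000W)$. Compute $C$ with $\|C\|\le1$ and $\langle C,Z\rangle\ge\frac12\|Z\|_1$. For the factor supplied by Lemma 7, the atom $B\otimes(\pi C/2)$ has value
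$$\tfrac12\langle C,\pi\Lambda B\rangle\ge\eta^2/(1000W).$$

*Case 3: $\sum_i\Gamma(A_i''\otimes A_i')\ge\eta/4$.* This is Case 2 for the test $(X^\top,Y^\top)$, whose value on $B\otimes C$ is $\Gamma(C\otimes B)$.

*Case 4: $\sum_i\Gamma(A_i''\otimes A_i'')\ge\eta/4$.* Since $\Psi$ is doubly substochastic,
$$\sum_i\|A_i''\|_F^2\le2D,\qquad\sum_iA_i''A_i''^\top\preceq4I,\qquad\sum_iA_i''^\top A_i''\preceq4I. \tag{5}$$
Flatness gives $\langle C,\Lambda B\rangle=\mathbb E\langle YC,BX\rangle\le\|B\|_F\|C\|_F/d$, so $\|\Lambda\|\le1/d$. By Fact 2, a sample mean $\hat\Lambda$ of the maps $Y^\top\otimes X^\top$ satisfies $\|\hat\Lambda-\Lambda\|\le\xi/d$. The value $\xi\le\eta/(16\chi)$ is fixed below.

Let $\mathcal B=\frac d2\pi\hat\Lambda\pi$. Then $\|\mathcal B\|\le1$, and
$$\sum_i\langle A_i'',\mathcal BA_i''\rangle\ge\tfrac d2(\eta/4-2\chi\xi)\ge\eta d/16. \tag{6}$$
Apply Lemma 6 to $\mathcal B$ with accuracy $\epsilon'=\eta/(256\chi)$ and $D'=\epsilon'^2D$.

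Suppose outcome (b) occurred. By (5), $\sum_i\|A_i''-QA_i''Q\|_F^2\le8D'$. The left side of (6) would then be at most
$$2D\epsilon'+2\sqrt{2D\cdot8D'}=10D\epsilon'<\eta d/16,$$
a contradiction.

So we obtain $B,C$ with $\langle\pi C,\hat\Lambda\pi B\rangle\ge\gamma_1$, where $\gamma_1=(\eta/(\chi\ell))^{O(1)}$ does not depend on $\xi$. By (4), replacing $\hat\Lambda$ with $\Lambda$ changes this value by at most $2\chi\xi$. Take $\xi=\min(\eta,\gamma_1)/(16\chi)$. Then the atom $(\pi B/2)\otimes(\pi C/2)$ has value at least $\gamma_1/8$. ∎

In (3), $W$ is not multiplied by any power of $\chi$. This is what allows the lemma to be used over many stages.

### 4.3 Shrinking the Exceptional Subspace

**Lemma 9.** Let $\rho\ge1$, $D\le n$ and $\epsilon\in(0,1)$. Suppose we have a $(D,10^{-6}\epsilon^2)$-sketch of length at most $r$ and weight at most $W$, with $r,W\ge1$. In $\mathrm{poly}(rW\rho\ell/\epsilon)$ units we can compute a $(D/\rho,\epsilon)$-sketch of length $\mathrm{poly}(W\rho\ell/\epsilon)$ and weight
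$$O(W/\epsilon^3)+(\rho\ell/\epsilon)^{O(1)}.$$

*Proof.* Put $d=D\Delta/(88\rho)$ and $\eta=\epsilon/50$. Let $\gamma\le\eta$ be given by (3), and let $s=\epsilon\gamma/(36p)$.

> **Algorithm 1 (Refine).** Start with $Q=I$ and $\mathcal H=0$, and repeat:
>
> 1. Probe $\mathcal E=(\Psi-\mathcal H)_Q$. If $\|\mathcal E\|\le\epsilon$ is certified, return $(Q,\mathcal H)$.
> 2. Compute estimates $a$ of $\Gamma(\Psi)$ and $a'$ of $\Gamma'(\Psi)$, to within $\epsilon/1000$.
> 3. If $a\le\epsilon/20$, set $\mathcal H\leftarrow(1-s)\mathcal H$.
> 4. Otherwise, if $a'\le\epsilon/40$, set $Q\leftarrow Q'$.
> 5. Otherwise, apply Lemma 8 to $\Gamma'$ and the given sketch, and set $\mathcal H\leftarrow\mathcal H+s\mathcal A_{Q'}$.

The potential $\|\mathcal E\|_p^2$ starts at most $2$. Each update lowers it.

- In Step 3, $\mathcal F=-\mathcal H_Q$ has norm at most $1+\sqrt2$, and $\Gamma(\mathcal F)=\Gamma(\mathcal E)-\Gamma(\Psi)\ge\eta$. By Lemma 5(ii), the potential drops by at least $s\epsilon\gamma/2$.
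- In Step 4, $\Gamma(\Psi)-\Gamma'(\Psi)\ge\epsilon/50$. By Lemma 5(iii), it drops by at least $\Delta$.
- In Step 5, $\Gamma'(\Psi)\ge\eta$, so $\Gamma(\mathcal A_{Q'})=\Gamma'(\mathcal A)\ge\gamma$. By Lemma 5(ii), it drops by at least $s\epsilon\gamma/2$.

Step 4 therefore runs at most $2/\Delta$ times, and the corank is at most $88d/\Delta=D/\rho$. Steps 3 and 5 run at most $4/(s\epsilon\gamma)$ times. This bounds the length and the cost, and shows that the weight is at most $4/(\epsilon\gamma)$. Now substitute $\chi=88\rho/\Delta$ in (3). ∎

*Proof of Theorem 3.* Fix an integer $t$ and let $\rho=\lceil(2n)^{1/t}\rceil$. Define $\epsilon_t=\epsilon$ and $\epsilon_{j-1}=10^{-6}\epsilon_j^2$. The pair $(0,0)$ is an $(n,\epsilon_0)$-sketch. Apply Lemma 9 with accuracies $\epsilon_1,\dots,\epsilon_t$ in turn. The final corank is less than one, so $Q=I$ and $\|\Psi-\mathcal H\|\le\epsilon$.

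We have $\prod_j\epsilon_j^{-1}=(2/\epsilon)^{O(2^t)}$. Hence every weight is at most $(\rho\ell)^{O(1)}(2/\epsilon)^{O(2^t)}$, where the first exponent does not depend on $t$. Each length is polynomial in the previous weight and in $\rho\ell/\epsilon_j$. So all lengths and costs are at most
$$n^{O(1/t)}\,\ell^{O(1)}\,(2/\epsilon)^{O(2^t)}.$$
Take $t$ to be a sufficiently large multiple of $1/\nu$. ∎

## 5 Solving Shifted Laplacian Systems

**Theorem 4.** Let $\mathcal L$ be a Laplacian with $\|\mathcal L\|\le K\alpha$, where $K\ge2$. With high probability, in $(nK)^{o(1)}$ units we can build a $\frac12$-solver for $\mathcal M_\alpha$ that costs $(nK)^{o(1)}$ units to apply. Consequently $\Psi_\alpha$ can be applied with error $\tau\le\frac12$ in $(nK)^{o(1)}\log(1/\tau)$ units.

*Proof.* Fix $\nu$. Let $h\ge(c_\nu+1)/\nu$ be a constant power of two, and put $\sigma=K^{-1/h}$ and $a_j=K\alpha\sigma^j$. The map $\mathcal I/(2a_0)$ is a $\frac12$-solver for $\mathcal M_{a_0}$.

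> **Algorithm 2 (Lower-Shift).** For $j=0,\dots,h-1$, given a $\frac12$-solver for $\mathcal M_{a_j}$:
>
> 1. Improve it to a $(\sigma/8)$-solver $\mathcal Z$ by Richardson iteration.
> 2. By Lemma 4(a) and $O(\sigma^{-1}\log(nK))$ Richardson steps, obtain a linear map within $\sigma/(32n^2)$ of $\Psi_{a_{j+1}}$.
> 3. Make this map doubly substochastic by Lemma 1(c). Apply Theorem 3 with accuracy $\sigma/8$ to obtain $\mathcal H$.
> 4. Take $(\mathcal I+(\sigma^{-1}-1)\mathcal H)\mathcal Z$ as the solver for $\mathcal M_{a_{j+1}}$.

We have $\|\mathcal H-\Psi_{a_{j+1}}\|\le\sigma/8+\sigma/8$, so Lemma 4(b) proves correctness. Every solver is built from $\mathcal L$ and Kronecker products by sums and compositions. Its adjoint can therefore be applied at the same cost.

Let $r=n^\nu(\ell/\sigma)^{c_\nu}$, and let $C_j$ be the cost of applying the $j$-th solver. Then $C_{j+1}=O(\ell)(C_j+1)+O(r)$, so $C_j\le O(\ell)^hr$. The construction in each round takes $O(r\sigma^{-1}\ell^2C_j)$ units. Since $\sigma^{-(c_\nu+1)}\le K^\nu$, the total is $(nK)^{2\nu}\ell^{O_\nu(1)}$. As $\nu$ is arbitrary, the theorem follows. ∎

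## 6 Computing Operator Scalings

Suppose $\operatorname{cap}(T)\ge e^{-F}$, so that $f\ge n-F$. For $\lambda\in(0,1]$ define
$$\operatorname{reg}(S)=\lambda\operatorname{tr}(S+S^{-1}),\qquad f_\lambda=f+\operatorname{reg}.$$
In this section we set
$$D=\lceil\log_2((F+4n)/\lambda)\rceil,\qquad U=F+18nD .$$

### 6.1 The Local Model

Let $G=L\oplus R$ be the current scaling. Put $S=G^\top G$, $V=GG^\top$ and $\tilde T=T_{L,R}$. For symmetric $Z=Z_1\oplus Z_2$, define
$$\varphi(Z)=f_\lambda(G^\top e^ZG)=\langle e^{Z_1},\tilde T(e^{Z_2})\rangle-\operatorname{tr}Z-\ln\det S+\lambda\operatorname{tr}(e^ZV+e^{-Z}V^{-1}).$$
On $2n\times2n$ matrices, the map $\Phi(X)=\tilde T(X_{22})\oplus\tilde T^*(X_{11})$ is self-adjoint and CP. Let $\mathcal L$ be the Laplacian with this $\Phi$ and with $N=\Phi(I)+\lambda(V+V^{-1})$. Let $J=I\oplus(-I)$.

The first two derivatives of $t\mapsto\varphi(tZ)$ at zero are $\langle g,Z\rangle$ and $E(Z)$, where
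$$g=\Phi(I)-I+\lambda(V-V^{-1}),\qquad E(Z)=\operatorname{tr}(NZ^2)+2\langle Z_1,\tilde T(Z_2)\rangle=\langle JZ,\mathcal L(JZ)\rangle .$$
Expand $\varphi(tZ)$ in eigenbases of $Z_1$ and $Z_2$. It is an affine function of $t$ plus a nonnegative combination of exponentials $e^{ct}$ with $|c|\le2\|Z\|$. In particular, it is convex in $t$. For $|c|\le2$ we have $c^2/4\le e^c-1-c\le2c^2$, and so
$$\tfrac14E(Z)\le\varphi(Z)-\varphi(0)-\langle g,Z\rangle\le2E(Z)\qquad\text{for }\|Z\|\le1. \tag{7}$$
Write $w(Z)=-\langle g,Z\rangle-E(Z)$. For $\|Z\|\le1$, (7) implies
$$\varphi(0)-\varphi(Z/2)\ge\tfrac12w(Z),\qquad w(Z/4)\ge\tfrac14\big(\varphi(0)-\varphi(Z)\big). \tag{8}$$

### 6.2 The Regularized Problem

**Lemma 10.** For $\delta\in(0,1)$, in $D\cdot(U/\delta)^{o(1)}$ units we can find $(L,R)$ such that
$$f_\lambda(S)\le\min\{f_\lambda(I),\ \min f_\lambda+\delta\}.$$
This pair is a $\big(\operatorname{reg}(S)+4\sqrt{U\delta}\big)$-scaling.

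*Proof.* **The sublevel set.** Suppose $f_\lambda(S)\le f_\lambda(I)=n+4n\lambda$. Then $\operatorname{reg}(S)\le F+4n$, so the spectrum of $S$ lies in $[e^{-D},e^D]$. In particular, a minimizer $S^*$ exists. Moreover, $\operatorname{tr}\tilde T(I)=f(S)+\ln\det S\le5n+2nD$. Hence $\operatorname{tr}N\le U$ and $\|g\|_1\le2U$.

Let $\mathrm{gap}=f_\lambda(S)-f_\lambda(S^*)$ and $Z^*=\log(G^{-\top}S^*G^{-1})$. Then $\|Z^*\|\le2D$. Convexity gives $\varphi(0)-\varphi(Z^*/(2D))\ge\mathrm{gap}/(2D)$. By (8),
$$w\big(Z^*/(8D)\big)\ge\mathrm{gap}/(8D). \tag{9}$$

**One step.** Let $\mu=\delta/(100nD)$. We apply Lemma 3 to the Laplacian $\mathcal L+\mu\mathcal I$ and the linear term $-Jg$, with a fixed $m=O(\log(U/\delta))$. For symmetric block-diagonal $Z$ with $\|Z\|\le1$,
$$w(Z)-\delta/(50D)\le\operatorname{val}(JZ)\le w(Z).$$
The maps $\Psi_j$ and $\operatorname{clip}$ preserve symmetric block-diagonal matrices, so each candidate $JX_j$ is a valid step. If $\mathrm{gap}>\delta$, then (9) and Lemma 3 show that some candidate has
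$$w(JX_j)\ge\frac{\mathrm{gap}}{10D(m+2)^2}.$$
Set $\zeta=\delta/(20D(m+2)^2)$.

> **Algorithm 3 (Regularized-Scale).** Start with $G=I$, and repeat:
>
> 1. Approximate the candidates $JX_0,\dots,JX_m$ using Theorem 4. Let $Z$ be the one with the largest $w(Z)$.
> 2. If $w(Z)\le\zeta$, return $G$. Otherwise set $G\leftarrow e^{Z/4}G$.

**Precision.** The map $\operatorname{clip}$ is 1-Lipschitz in Frobenius norm. So Theorem 4, with $K=\mathrm{poly}(U/\delta)$, gives each candidate to any Frobenius error $\tau=\mathrm{poly}(\delta/U)$ in $(U/\delta)^{o(1)}$ units. We project it onto the symmetric block-diagonal matrices and divide by $1+\tau$, which ensures $\|Z\|\le1$.

Both $w$ and $\varphi$ are $\mathrm{poly}(U)$-Lipschitz on this ball. We can therefore choose $\tau$ so that the loss in $w$ is at most $\zeta$. Similarly, replacing $e^{Z/4}$ by its Taylor polynomial of degree $O(\log(U/\delta))$ changes the new value of $f_\lambda$ by at most $\zeta/6$.

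**Convergence.** By (8), each update lowers $f_\lambda$ by at least $w(Z)/3$, so the iterates stay in the sublevel set. While $\mathrm{gap}>\delta$, we have
$$w(Z)\ge\frac{\mathrm{gap}}{20D(m+2)^2}>\zeta .$$
Thus the algorithm continues, and the gap shrinks geometrically from its initial value of at most $U$. Once $\mathrm{gap}\le\delta$, at most $3\delta/\zeta$ further updates occur. The total number of iterations is $O(D\log^3(U/\delta))$.

**Scaling error.** At the output, take $Z=-t\operatorname{sign}(g)$ with $t=\sqrt{\delta/(4U)}$. Lemma 1(b) gives $E(Z)\le2Ut^2$. By (7), $\delta\ge t\|g\|_1-4Ut^2$, that is, $\|g\|_1\le4\sqrt{U\delta}$. The scaling error is $\|\Phi(I)-I\|_1\le\|g\|_1+\operatorname{reg}(S)$. ∎

### 6.3 Proofs of the Main Theorems

In both proofs we take $\delta=\epsilon^2/(64U)$. The output of Lemma 10 is then an $\epsilon$-scaling whenever $\operatorname{reg}(S)\le\epsilon/2$.

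*Proof of Theorem 1.* Let $(L_0,R_0)$ be the exact scaling, normalized so that $\|L_0\|=\|R_0\|$. Since
$$\sum_i\|L_0A_iR_0^\top\|_F^2=n=\sum_i\|A_i\|_F^2,$$
the common norm lies in $[1,\kappa]$. Hence $S_0=L_0^\top L_0\oplus R_0^\top R_0$ has spectrum in $[\kappa^{-2},\kappa^2]$.

The computation of Section 6.1 with $\lambda=0$ gives $g=0$ at $S_0$. By convexity, $S_0$ minimizes $f$. So we may take $F=4n\ln\kappa$.

Apply Lemma 10 with $\lambda=\epsilon/(16n\kappa^2)$. Since $\operatorname{reg}(S_0)\le\epsilon/4$, the output satisfies
$$\big(f(S)-\inf f\big)+\operatorname{reg}(S)\le\epsilon/4+\delta\le\epsilon/2. \tag{10}$$
Both terms on the left are nonnegative, so the output is an $\epsilon$-scaling. The running time follows from $D=O(\log(n\kappa/\epsilon))$ and $U=O(nD)$. ∎

*Proof of Theorem 2.* We use Lemma 10 as a proximal point step, with $\lambda=\epsilon/(16n)$. Then $D=O(\log(nF/\epsilon))$, so one call costs $(nF/\epsilon)^{o(1)}$ units. Its output satisfies $f(S)+\operatorname{reg}(S)\le n+\epsilon/4$.

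If $\operatorname{reg}(S)\le\epsilon/2$, we stop. Otherwise $f(S)\le n-\epsilon/4$. In that case let $x=\operatorname{tr}T_{L,R}(I)$, replace $T$ by its normalized scaling $(n/x)T_{L,R}$, and repeat. The replacement increases $\ln\operatorname{cap}$ by
$$\ln\det S+n\ln(n/x)\ge\ln\det S+n-x=n-f(S)\ge\epsilon/4 .$$
In particular, the bound $\operatorname{cap}\ge e^{-F}$ remains valid. A normalized map has capacity at most $\det T(I)\le1$, so there are at most $4F/\epsilon+1$ calls. We multiply the scalings together as we go, so evaluating the current map always costs $O(1)$ units. ∎

## 7 Applications

### 7.1 Noncommutative Rank

The rank of $\sum_ix_iA_i$ over the free skew field equals
$$n-\max_{\mathcal V}\Big(\dim\mathcal V-\dim\sum_iA_i\mathcal V\Big),$$
where $\mathcal V$ ranges over subspaces [FR04]. Call $\mathcal V$ *shrunk* if the difference in parentheses is positive. We use the following bound of [GGOW20]: if the $A_i$ are integer matrices with no shrunk subspace, then the unnormalized map has $\operatorname{cap}(T)\ge n^{-2n}$.

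**Theorem 5.** Suppose the $A_i$ have integer entries of magnitude at most $M$. With high probability, their noncommutative rank can be computed in $kn^\omega\,(n\log(knM))^{1+o(1)}$ real arithmetic operations.

*Proof.* We first decide whether a shrunk subspace exists. If none does, then after normalization $\operatorname{cap}(T)\ge e^{-F}$ with $F=n\ln(kn^3M^2)$. Run Theorem 2 with this $F$ and $\epsilon=\frac12$. Reject if the algorithm exceeds its time bound or attempts an undefined operation. Accept if it returns invertible $L,R$ whose scaling error is verified, by diagonalization, to be less than one.

If there is no shrunk subspace, we accept with high probability. If there is one, the scaled Kraus operators $B_i$ also have one. Let $P$ project onto it, and let $P'$ project onto the sum of its images. Then
$$\langle P,T^*_{L,R}(I)\rangle=\sum_i\|B_iP\|_F^2\le\sum_i\|P'B_i\|_F^2=\langle P',T_{L,R}(I)\rangle .$$
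So the scaling error is at least $\operatorname{rank}P-\operatorname{rank}P'\ge1$, and we never accept.

To test whether the rank is at least $n-c$, pad each $A_i$ with $c$ zero rows and columns. Add as Kraus operators all matrix units $e_ae_b^\top$ with $\max(a,b)>n$. Their contribution to the map is evaluated in $O(n^2)$ time.

A subspace not contained in $\mathbb R^n$ now has full image. A nonzero $\mathcal V\subseteq\mathbb R^n$ has image $(\sum_iA_i\mathcal V)\oplus\mathbb R^c$. So the new instance has no shrunk subspace exactly when the rank is at least $n-c$. Binary search on $c$ completes the proof. ∎

### 7.2 Capacity and Kronecker Covariance Estimation

By (10), the output of Theorem 1 satisfies
$$\ln\operatorname{cap}(T)\le f(S)-n\le\ln\operatorname{cap}(T)+\epsilon/2 .$$
This determines the capacity to within a factor $1+\epsilon$ in the same running time.

Now suppose $A_1,\dots,A_k$ are samples of a centered Gaussian $n\times n$ matrix whose precision matrix is a Kronecker product $S_1\otimes S_2$. After a scalar normalization of the data, the negative log-likelihood is $\frac{kn}2f(S)$ plus a constant. If a maximum likelihood estimate exists with factors of condition number at most $\kappa^2$, then Theorem 1 minimizes $f$ to additive error $\epsilon$.

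## A Facts About Completely Positive Maps

*Proof of Lemma 1.* The *Choi matrix* of a map $\mathcal E$ has entry $\mathcal E(e_ce_d^\top)_{ab}$ in position $((a,c),(b,d))$. It is a rearrangement of the entries of $\mathcal E$. It is symmetric exactly when $\mathcal E$ commutes with transposition. It is symmetric positive semidefinite exactly when $\mathcal E$ is CP, so the CP maps form a closed convex cone.

For $\Phi=\sum_iA_i\otimes A_i$, Cauchy–Schwarz gives
$$|\langle Y,\Phi X\rangle|=\Big|\sum_i\langle A_i^\top Y,XA_i^\top\rangle\Big|\le\langle Y,\Phi(I)Y\rangle^{1/2}\,\langle X,X\Phi^*(I)\rangle^{1/2}. \tag{11}$$

(a) The first claim follows from (11). For the second, apply $\Psi$ to $-\|X\|I\preceq X\preceq\|X\|I$.

(b) By (11), $|\langle X,\Phi X\rangle|\le\frac12\langle X,NX+XN\rangle$, which gives the two inequalities. By the Lie product formula,
$$e^{-t\mathcal L}=\lim_{j\to\infty}\big((e^{-tN/2j}\otimes e^{-tN/2j})\,e^{t\Phi/j}\big)^j$$
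is CP. Hence so is $\Psi_\alpha=\alpha\int_0^\infty e^{-\alpha t}e^{-t\mathcal L}\,dt$. This map is self-adjoint, and $I-\Psi_\alpha(I)=\Psi_\alpha(N-\Phi(I))/\alpha\succeq0$.

(c) The map $\Psi_1(X)=\frac12(\hat\Psi(X)+\hat\Psi(X^\top)^\top)$ is within $\tau$ of $\Psi$. Its Choi matrix is symmetric, and is within $n\tau$ of that of $\Psi$ in Frobenius norm. The map $X\mapsto\operatorname{tr}(X)I$ has norm $n$, and its Choi matrix is the identity. So
$$\Psi_2(X)=\Psi_1(X)+n\tau\operatorname{tr}(X)I$$
is CP and within $2n^2\tau$ of $\Psi$. Both $\Psi_2(I)$ and $\Psi_2^*(I)$ are at most $(1+2n^2\tau)I$. The required map is $\Psi_2/(1+2n^2\tau)$. ∎

## B Proofs for Section 4

*Proof of Lemma 5.* **The test.** Let $\phi=\|\mathcal E\|_p$, $\mathcal U=(\mathcal E^*\mathcal E)^q$ and $\mathcal V=\mathcal E\mathcal U$. Then $\|\mathcal V\|_F^2=\phi^p$. By Hölder's inequality, $\phi^{p-2}\le\|\mathcal U\|_F^2\le2\phi^{p-2}$.

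Let $\Omega$ be a standard Gaussian matrix. Using Fact 2 on $\|\mathcal U\Omega\|_F^2$ and $\|\mathcal V\Omega\|_F^2$, compute
$$u_1\in[\|\mathcal U\|_F,\,2\|\mathcal U\|_F],\qquad u_2\in[\|\mathcal V\|_F,\,2\|\mathcal V\|_F].$$
If $u_2^2\le\epsilon^p$, then $\|\mathcal E\|\le\phi\le\epsilon$, and we stop. Otherwise $\phi\ge\epsilon/2$, and we take $X=\mathcal U\Omega/u_1$ and $Y=\mathcal V\Omega/u_2$. This is a test supported on $Q$.

The derivative of $\|\cdot\|_p$ at $\mathcal E$ in direction $\mathcal F$ is $\partial(\mathcal F)=\phi^{1-p}\operatorname{tr}(\mathcal V^*\mathcal F\mathcal U)$. Hence $\Gamma=\theta\,\partial$, where $\theta=\phi^{p-1}/(u_1u_2)\in[\frac16,1]$. Since $\partial(\mathcal E)=\phi$, property (i) follows.

**Flattening.** Start with $Q'=Q$ and $v=4$. Let $\Sigma$ denote $\mathbb E[XX^\top+X^\top X+YY^\top+Y^\top Y]$ for the test restricted to the current $Q'$. We always have $\operatorname{tr}\Sigma\le4$, and we maintain $\|\Sigma\|\le v$.

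While $v>1/d$, estimate and diagonalize $\Sigma$ on the range of $Q'$, with total error at most $v/16$. Remove from $Q'$ the computed eigenvectors with eigenvalue at least $v/4$. Each of these satisfies $x^\top\Sigma x\ge3v/16$, so there are at most $22/v$ of them.

For the new $Q'$, the new $\Sigma$ is at most $Q'\Sigma Q'\preceq(5v/16)I$. We may therefore halve $v$. The loop ends after $O(\log n)$ rounds with a $d$-flat restriction, having removed at most $44d$ dimensions.

**Property (ii).** For $p\ge2$, the inequality of [BCL94] gives
$$\tfrac12\big(\|\mathcal A+\mathcal F\|_p^2+\|\mathcal A-\mathcal F\|_p^2\big)\le\|\mathcal A\|_p^2+(p-1)\|\mathcal F\|_p^2$$
for all $\mathcal A,\mathcal F$. So $s\mapsto\|\mathcal E-s\mathcal F\|_p^2-(p-1)s^2\|\mathcal F\|_p^2$ is concave and lies below its tangent at zero. If $\|\mathcal F\|\le3$, $\partial(\mathcal F)\ge\gamma$ and $s=\epsilon\gamma/(36p)$, this yields
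$$\|\mathcal E-s\mathcal F\|_p^2\le\phi^2-2s\phi\gamma+18ps^2\le\phi^2-s\epsilon\gamma/2. \tag{12}$$
Since $\Gamma(\mathcal F)\ge\gamma$ implies $\partial(\mathcal F)\ge\gamma$, property (ii) follows.

**Property (iii).** Let $\mathcal P=\mathcal I-Q'\otimes Q'$, $a=\mathbb E\|\mathcal PX\|_F^2$ and $b=\mathbb E\|\mathcal PY\|_F^2$. By Cauchy–Schwarz, the hypothesis implies $\sqrt a+\sqrt b\ge\epsilon/50$.

Since $u_2^2\ge\phi^p$, we have $\partial(\mathcal P\mathcal E)=\phi^{1-p}\|\mathcal P\mathcal V\|_F^2\ge\phi b$. Next put $\mathcal S=\mathcal E^*\mathcal E/\phi^2$ and $z=\operatorname{tr}(\mathcal P\mathcal S^{p/2})\le1$. Hölder's inequality in an eigenbasis of $\mathcal S$ gives
$$a\le\operatorname{tr}(\mathcal P\mathcal S^{p/2-1})\le(n^2)^{2/p}z^{1-2/p}\le2\sqrt z .$$
Hence $\partial(\mathcal E\mathcal P)=\phi z\ge\phi a^2/4$.

The map $\mathcal F_0=\mathcal P\mathcal E+\mathcal E\mathcal P$ therefore satisfies $\partial(\mathcal F_0)\ge\phi(b+a^2/4)\ge c\epsilon^5$ for an absolute constant $c>0$. Also $\|\mathcal F_0\|\le2\sqrt2<3$. By (12), for a suitable $s$ and $c_0$,
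$$\|\mathcal E-s\mathcal F_0\|_p^2\le\phi^2-c_0\epsilon^{12}/p .$$
Finally, $(\mathcal E-s\mathcal F_0)_{Q'}=\mathcal E_{Q'}$, and multiplying by projections does not increase a Schatten norm. This proves (iii). ∎
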